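\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\negl}{\tilde o}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{example}{Example}

\title{Overlap Gaps and Lifted Landscapes: \\ Clusters, Semidefinite Programs, and Extension Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

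\begin{document}
\maketitle

\begin{abstract}
The overlap gap property (OGP) is a standard source of evidence that a random optimization problem is hard. Its rigorous consequences, however, concern algorithms that are stable or local in one chosen description of the solution space. Li and Schramm showed that shortest path has the OGP although a small linear program solves it, and Koehler and Shin showed that the gap disappears when paths are lifted to trees. This leaves open whether an overlap gap says anything about a problem once we are free to reformulate it.

We show that it does. Consider maximizing a Gaussian linear objective over an arbitrary finite set. Suppose that the near-optimal solutions have an overlap gap of any constant width and that the clusters are narrow. Then every linear or semidefinite relaxation, with arbitrary auxiliary variables, either has an integrality gap on the random instance or has size at least a fixed power of the number of clusters. We assume no symmetry, product structure, chaos property or correlated ensemble. A small convex lift can therefore coexist with such a gap only if there are polynomially many clusters, as there are for shortest path. We also prove a version for a single arbitrary instance, and show that any $M$ points of the unit ball at pairwise distance $\Omega(1)$ have semidefinite extension complexity $M^{\Omega(1)}$.
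\end{abstract}

\tableofcontents

\section{Introduction}

Much of what is believed about random optimization problems rests on unconditional lower bounds against restricted classes of algorithms. Two families of such bounds have developed side by side. The first is geometric: when near-optimal solutions fall into well-separated clusters, local and stable algorithms fail \cite{GS,Gam}. The second concerns convex relaxations, and shows that no small linear or semidefinite program captures the problem \cite{Yan,LRS}. A bound of the first kind is tied to one description of the solution space. A bound of the second kind covers a whole class of reformulations at once.

\paragraph{The shortest path problem and its lift.}
Li and Schramm \cite{LS} proved that near-shortest paths in a sparse random graph have the OGP. The problem is nevertheless easy, and it has a compact flow formulation. They asked which feature separates it from the problems believed to be hard, and suggested that lower bounds should be aimed at linear and semidefinite programs, which need not be stable.

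Koehler and Shin \cite{KS} then showed that the obstruction belongs to the landscape of paths. On the landscape of shortest path \emph{trees} there is no overlap gap and no free energy barrier, and local search is the network simplex method for a flow program. They compared this to extended formulations of polytopes, and asked whether ideas from extension complexity can be brought to bear on overlap gaps.

\paragraph{Which gaps can be lifted away?}
After these two works, one could suspect that the OGP has no bearing on convex programming, and that any particular gap might be the result of poorly chosen variables. We prove that this is not so. Informally:
\begin{enumerate}
\item An overlap gap with narrow clusters is by itself a lower bound against all linear and semidefinite lifts. The plain single-instance OGP suffices, even if it holds only with probability $1/2$.
\item The lower bound is a fixed power of the number of clusters. A polynomial number of near-optimal solutions is the first of the possible explanations listed in \cite{LS}. For convex programming, it is the only way such a gap can be harmless.
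\end{enumerate}

\subsection{Background on the OGP and on lifts}

Let $\Ball$ be the Euclidean unit ball of $\R^d$. We encode solutions as a finite set $X\subset\Ball$ of feature vectors on which the objective is linear. For example, a path is encoded by its normalized edge indicator, and a spin configuration $s$ of a $p$-spin model by the normalized tensor $s^{\otimes p}$. For $A\subset\R^d$ write $h_A(b)=\sup_{x\in A}\ip bx$. The \emph{window} of depth $\Delta$ for the objective $b$ is
\[
X_\Delta(b)=\{x\in X:\ip bx\ge h_X(b)-\Delta\}.
\]

\begin{definition}[Overlap gap, see \cite{Gam}]
Let $0\le 2\nu<\delta$. A window has a \emph{$(\nu,\delta)$-gap} if no two of its points have distance in the interval $(\nu,\delta)$. In that case, being at distance at most $\nu$ is an equivalence relation on the window, and its classes are the \emph{clusters}.
\end{definition}

\begin{definition}[Lifts, see \cite{Yan,LRS}]
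A set $Q\subset\R^d$ has a \emph{lift of size $r$} if $Q=\{\pi(Z):Z\in\mathcal L,\ Z\succeq0\}$ for an affine subspace $\mathcal L$ of the symmetric $r\times r$ matrices and an affine map $\pi$. If also $X\subset Q$, then $Q$ is a \emph{relaxation of $X$ of size $r$}. Its value on the objective $b$ is $h_Q(b)\ge h_X(b)$.
\end{definition}

Linear programs are the special case of diagonal matrices. The least size of a lift of $\conv X$ is its \emph{semidefinite extension complexity}, which is at most $|X|$. As usual, a relaxation may depend on $X$ in any way, but not on the objective.

\subsection{Our results}

Throughout, $g$ and $z$ are independent standard Gaussian vectors in $\R^d$, and $w(A)=\E h_A(z)$ is the Gaussian width. No constant depends on $d$.

\subsubsection{Random objectives}

\begin{theorem}[Overlap gaps obstruct all small lifts]\label{thm:main}
For every $\delta\in(0,1]$ there is $c>0$ with the following property. Let $X\subset\Ball$ be finite, let $\beta=w(X)$ be the expected optimum, and let $\mu\in(0,1]$ satisfy $N:=\mu\beta^2\ge1/c$. Suppose that, with probability at least $1/2$, the window $X_{\mu\beta}(g)$ has a $(\nu,\delta)$-gap and
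\begin{equation}\label{eq:narrow}
\nu^2\log|X_{\mu\beta}(g)|\le cN .
\end{equation}
Then every relaxation $Q$ of $X$ of size at most $e^{cN}$ satisfies
\[
\E h_Q(g)\ge(1+c\mu)\,\E h_X(g).
\]
Moreover, outside an event of probability $O(1/N)$, a window with these two properties has $\exp(\Theta_\delta(N))$ clusters.
\end{theorem}

In mean-field models on $n$ variables, $\beta^2$ and $\log|X|$ are both of order $n$. For constant $\mu$ the theorem then gives a constant-factor integrality gap for all relaxations of size $e^{\Omega(n)}$, which is optimal up to the constant in the exponent.

In the other direction, suppose that $\conv X$ has a lift of polynomial size, as it does for spanning trees, bipartite matchings, or paths in an acyclic graph. Then the hypothesis can hold only in windows with polynomially many clusters.

\begin{remark}[Narrow clusters]
Condition \eqref{eq:narrow} holds automatically when solutions are isolated, that is, when $\nu=0$. When $\log|X_{\mu\beta}(g)|=O(N)$, it asks that $\nu$ be a small constant. Some such condition is necessary. The set $\{\pm2^{-1/2}\}\times\{\pm\nu/(2\sqrt n)\}^n$ has a $(\nu,1)$-gap in every window and $\beta^2\asymp\nu^2n$, but its convex hull is a box with $2n+2$ facets.
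\end{remark}

\begin{example}[The hypothesis in a standard model]
Take the Ising $p$-spin model $X=\{n^{-p/2}s^{\otimes p}:s\in\{\pm1\}^n\}$. Fix a small $\mu$, then a large even $p$, and let $n\to\infty$. The Gilbert--Varshamov bound and Slepian's inequality give $\beta=(1-o_p(1))\sqrt{2n\log2}$. With high probability, every point of the window then has energy at least $(1-2\mu)\sqrt{2n\log 2}$.

The expected number of such points is at most $2^{4\mu n}$. The expected number of such pairs with inner product in $[1/2,1-20\mu]$ is at most $2^{n(1+o_p(1))}2^{-n(1+6\mu)}\to0$. Hence the window has a $(\sqrt{40\mu},1)$-gap and $\nu^2\log|X_{\mu\beta}(g)|\le120\mu N$, so Theorem~\ref{thm:main} applies.
\end{example}

\subsubsection{Arbitrary instances}

The second result makes no distributional assumption. In it, $X$ may depend on a random graph, and $b$ may be the unweighted objective, as in \cite{LS}.

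\begin{theorem}[One instance suffices]\label{thm:det}
There is an absolute constant $\epsilon_0>0$, and for all $\delta,\kappa\in(0,1]$ a constant $c>0$, such that the following holds with $\epsilon=\epsilon_0\delta\sqrt\kappa$. Let $X\subset\Ball$ be finite with $|X|\ge1/c$. Suppose that for some $b\in\R^d$ and $\Delta>0$ the window $X_\Delta(b)$ has a $(c,\delta)$-gap, and that at least $|X|^\kappa$ of its clusters meet $X_{\epsilon\Delta}(b)$. Then $\conv X$ has no lift of size at most $|X|^c$.
\end{theorem}

In the shortest path problem, the paths within a factor $1+\epsilon$ of optimal are pairwise almost disjoint, and there are about $n^\epsilon$ of them \cite{LS}. A lower bound by a power of this number is consistent with the flow formulation.

\subsubsection{Separated sets}

A set is \emph{$\delta$-separated} if its distinct points are at distance at least $\delta$. Such a set has an overlap gap for every objective.

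\begin{corollary}\label{cor:sep}
For every $\delta\in(0,1]$ there is $c>0$ such that, if $X\subset\Ball$ is $\delta$-separated and $|X|\ge1/c$, then every relaxation $Q$ of $X$ of size at most $|X|^c$ has $w(Q)\ge(1+c)w(X)$.
\end{corollary}

This covers every spherical code of constant angular distance, and every code of constant relative distance over any alphabet. No algebraic structure is needed.

\subsection{Technical overview}

\paragraph{Nearly orthogonal families.}
Suppose that $M$ solutions are nearly orthogonal around some center, and add Gaussian noise $\sigma z$ to the objective. The best of them gains about $\sigma\sqrt{2\log M}$ at most. We show that a small relaxation gains $L\sigma\sqrt{\log M}$, where $L$ can be any constant if the overlaps are small enough (Proposition~\ref{prop:orth}). The feasible point is obtained by pseudo-calibration. To prove positivity, we run the noise as a Brownian motion and bound the negative part of the moment matrix by Gr\"onwall's inequality.

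\paragraph{From a gap to near-orthogonality.}
This is the main step. A gap of constant width does not make the clusters nearly orthogonal. If they are not, it is natural to pass to a subfamily correlated with one solution, since it lies in a smaller ball. The difficulty is that this subfamily may be hidden below other solutions. Its depth must stay within an \emph{absolute} constant of $\sigma\sqrt{\log M}$, however often we repeat the step.

We keep it there by revealing the objective along a Brownian motion and conditioning on the near-optimal solutions chosen so far. Shortly before the final time, this conditioning acts as a constant drift. After tilting the objective by the drift, the next solution is again the winner of an almost Gaussian competition, so its depth is controlled by the size of its own family. Separation guarantees that a constant amount of energy is left to compete for. If the relaxation is accurate, no large family can be nearly orthogonal, so the step can always be repeated. Each step reduces the squared radius by the same amount, which is eventually absurd.

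\paragraph{From clusters to separated sets.}
Small noise can only promote solutions that are already in the window. If the clusters are narrow, we can replace each by its best point. This leaves a separated set with a noisy objective.

\subsection{Related work}

\paragraph{Consequences of the OGP.}
Starting with \cite{GS}, overlap gaps have been used against local, stable and low-degree algorithms; see \cite{Gam}. Huang and Sellke \cite{HS} obtained strong low-degree hardness from ensemble gaps, and proposed the failure probability of the gap as a guide to running time. Theorem~\ref{thm:main} concerns a different class of algorithms, and its parameter is the number of clusters. We know of no earlier general implication from an overlap gap to a lower bound on convex relaxations.

\paragraph{Extension complexity.}
Lower bounds for linear lifts go back to \cite{Yan,FMPTW,Rot}, and those for semidefinite lifts of explicit polytopes to \cite{LRS}. Recent work gives exponential semidefinite bounds for matching \cite{OAI} and nearly exponential ones for constraint satisfaction \cite{KL}. These proofs use the combinatorial structure of the particular polytope, whereas our hypothesis is purely metric. Fawzi \cite{Faw} used Gaussian width to bound polyhedral approximations of the semidefinite cone. Kashyap \cite{Kas} showed that the standard linear relaxation for decoding cannot be exact for asymptotically good codes.

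\paragraph{Sources of the techniques.}
Pseudo-calibration is due to \cite{BHKKMP}. Proposition~\ref{prop:orth} is an instance of the expected principle that low-degree bounds obstruct semidefinite programs; see \cite{HKPRSS}, and \cite{BEHSWZ} for the relation to overlaps. We use it as a tool and prove the form we need. The drift is that of F\"ollmer \cite{Fol,Leh}, and is closely related to stochastic localization \cite{Eld}. Conditioning until correlations disappear is familiar from correlation rounding \cite{BRS}. The search for nearly orthogonal replicas around a common center is inspired by work of Panchenko \cite{Pan} and Subag \cite{Sub}, although we use no result from spin glass theory.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:orth} treats nearly orthogonal families, and Section~\ref{sec:sep} treats separated sets and proves Corollary~\ref{cor:sep}. Section~\ref{sec:ogp} proves Theorems~\ref{thm:main} and~\ref{thm:det}. Section~\ref{sec:conc} describes what remains open.

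\section{Preliminaries}\label{sec:prelim}

\subsection{Gaussian inequalities}
The first three facts can be found in \cite{BLM}.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} If $\Lambda$ is $L$-Lipschitz, then $\operatorname{Var}\Lambda(z)\le L^2$. For every probability density $p$ with respect to the Gaussian measure,
$\E[p\Lambda]\le\E\Lambda+L\sqrt{2\E[p\log p]}\le\E\Lambda+L\sqrt{2\log\E p^2}$.
\item\label{G2} If all points of a finite set $A$ have norm at most $\rho$, then $w(A)\le\rho\sqrt{2\log|A|}$.
\item\label{G3} (Sudakov.) If $A$ is $\delta$-separated, then $\log|A|\le C_0w(A)^2/\delta^2$, where $C_0$ is absolute.
\item\label{G4} If $\Lambda$ is $1$-Lipschitz, then $\|\Lambda(g\cos\alpha+z\sin\alpha)-\Lambda(g)\|_{L^2}\le\alpha$ for $\alpha\ge0$.
\end{enumerate}
For \ref{G4}, differentiate in $\alpha$. The velocity is a standard Gaussian vector independent of the position, so the derivative has $L^2$ norm at most $1$.

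\subsection{Bounded relaxations}
A set $Q$ with a lift of size $r$ has an affine hull of dimension $k\le r^2$. This hull meets $\Ball$ in a Euclidean ball, which is described by a matrix inequality of size $k+1$. Hence $Q\cap\Ball$ has a lift of size at most $3r^2$. We may therefore assume that relaxations lie in $\Ball$, so that $h_Q$ is convex and $1$-Lipschitz.

\subsection{The F\"ollmer drift}
We use the following standard description of a conditioned Brownian motion. It is obtained by applying Doob's transform for each value of $U$; see \cite{Fol,Leh}. Here $H$ denotes Shannon entropy.

\begin{lemma}\label{lem:follmer}
Let $B$ be a standard Brownian motion in $\R^d$. Let $U$ take finitely many values and be conditionally independent of $(B_s)_{s\le t_*}$ given $B_{t_*}$. For $t<t_*$ put $p_u(t,v)=\Pr(U=u\mid B_t=v)$ and $S_t=\nabla\log p_U(t,B_t)$. In the filtration generated by $U$ and $B$, on $[0,t_*)$, the process $S$ is a square-integrable martingale and $\widetilde B_t=B_t-\int_0^tS_s\,ds$ is a Brownian motion. Moreover, for $t<t'<t_*$,
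\[
H(U\mid B_t)-H(U\mid B_{t'})=\frac12\int_t^{t'}\E|S_s|^2\,ds .
\]
\end{lemma}

\section{Relaxations of nearly orthogonal families}\label{sec:orth}

\begin{proposition}\label{prop:orth}
For all $\delta\in(0,1]$ and $L>0$ there are $\eta\in(0,1)$ and $c>0$ with the following property. Let $Q\subset\Ball$ have a lift of size $r$, and let $A\subset Q$ consist of $M\ge1/c$ points, with $r\le M^c$. Suppose that for some $m\in\R^d$ the vectors $u_x=x-m$ satisfy
\[
\delta/2\le|u_x|\le1,\qquad|\ip{u_x}{u_{x'}}|\le\eta\qquad(x,x'\in A,\ x\ne x').
\]
Then for all $b\in\R^d$ and $\sigma>0$,
\[
\E h_Q(b+\sigma z)\ge\min_{x\in A}\ip bx+L\sigma\sqrt{\log M}.
\]
\end{proposition}

\subsection{The moment matrix}
Choose $\theta\ge100$ so large that $\theta\delta^2/12-6\ge L\sqrt{20\log\theta}$, and set
\[
\eta=\frac1{100\theta^2},\qquad K=\Big\lfloor\frac{\log M}{10\log\theta}\Big\rfloor,\qquad T=\frac{K\theta^2}2 .
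\]
For small enough $c$, the integer $K$ is as large as we wish in terms of $\theta$, and $r\le e^{K/4}$.

For $x\in A$ choose $Z_x\in\mathcal L$ with $Z_x\succeq0$ and $\pi(Z_x)=x$. Let $\overline Z$ be the average over $A$ of the matrices $Z_x\oplus1$. On the range of $\overline Z$, which contains the range of each of them, put $P_x=\overline Z^{-1/2}(Z_x\oplus1)\overline Z^{-1/2}$. The $P_x$ average to the identity, so at least half of them have trace at most $2(r+1)$. Let $\lambda$ be the uniform measure on these points $x$.

Let $W$ be a Brownian motion in $\R^d$. Define iterated integrals by $I_0=1$ and $I_k(t,x)=\int_0^tI_{k-1}(s,x)\ip{u_x}{dW_s}$, and put $f_t(x)=\sum_{k=0}^KI_k(t,x)$. Each $I_k(t,x)$ is a Hermite polynomial in $\ip{W_t}{u_x}$. Writing $R=\ip{u_x}{u_{x'}}$, we have
\begin{equation}\label{eq:hermite}
\E[I_k(t,x)I_l(t,x')]=\mathbf 1_{k=l}\frac{(tR)^k}{k!},\qquad
\E[f_t(x)f_t(x')]=e_K(tR):=\sum_{k\le K}\frac{(tR)^k}{k!}.
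\end{equation}
Finally, let $\Phi_x=\bigoplus_{k=0}^K\theta^ku_x^{\otimes k}$, and let $\Phi_x^{\rm top}$ be its component of degree $K$. The moment matrix is the martingale
\[
\cM_t=\E_{x\sim\lambda}\big[f_t(x)\,P_x\otimes\Phi_x\Phi_x^\top\big].
\]

\subsection{Approximate positivity}
Write $\cM_t^-\succeq0$ for the negative part of $\cM_t$, and $\|\cdot\|_F$ for the Frobenius norm.

\begin{lemma}\label{lem:neg}
We have $\E\|\cM_T^-\|_F^2\le e^{-K}$.
\end{lemma}

\begin{proof}
We have $d\cM_t=\sum_iG_i\,dW^i_t$, where $G_i=\E_\lambda[(f_t-I_K)\,u_{x,i}\,P_x\otimes\Phi_x\Phi_x^\top]$. Let $J_i$ contract the first index of a tensor with the $i$th basis vector, and send degree $0$ to zero. We extend it by the identity on the factor carrying $P_x$. Then $\sum_iJ_i^\top J_i\preceq I$ and $J_i\Phi_x=\theta u_{x,i}(\Phi_x-\Phi_x^{\rm top})$. Consequently
\[
G_i=\theta^{-1}\cM_tJ_i^\top+E_i'-E_i'',
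\]
where
\[
E_i'=\E_\lambda\big[f_t\,u_{x,i}\,P_x\otimes\Phi_x(\Phi_x^{\rm top})^\top\big],\qquad
E_i''=\E_\lambda\big[I_K\,u_{x,i}\,P_x\otimes\Phi_x\Phi_x^\top\big].
\]

\paragraph{The error terms.}
By \eqref{eq:hermite}, with $x,x'$ drawn independently from $\lambda$,
\begin{align*}
\sum_i\E\|E_i'\|_F^2&=\E_{x,x'}\big[e_K(tR)\,R\,\Tr(P_xP_{x'})\,\ip{\Phi_x}{\Phi_{x'}}\,(\theta^2R)^K\big],\\
\sum_i\E\|E_i''\|_F^2&=\E_{x,x'}\Big[\frac{(tR)^K}{K!}\,R\,\Tr(P_xP_{x'})\,\ip{\Phi_x}{\Phi_{x'}}^2\Big].
\end{align*}
Let $t\le T$. We always have $0\le\Tr(P_xP_{x'})\le4(r+1)^2$ and $|R|\le1$.

If $x\ne x'$, then $|\theta^2R|\le1/100$ and $|tR|\le K/200$. So $|\ip{\Phi_x}{\Phi_{x'}}|\le2$, and both $|e_K(tR)(\theta^2R)^K|$ and $|tR|^K/K!$ are at most $70^{-K}$.

The event $x=x'$ has probability at most $2/M\le2\theta^{-10K}$. On it, $|\Phi_x|^2\le(K+1)\theta^{2K}$, and $(tR)^K/K!\le e_K(tR)\le\theta^{2K}e^{K/2}$. Combining the two cases gives, for an absolute constant $C$,
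\begin{equation}\label{eq:err}
\sum_i\E\|E_i'-E_i''\|_F^2\le\mathcal E:=Cr^2K^270^{-K}.
\end{equation}

\paragraph{The negative part.}
Let $\chi$ be a smooth function that vanishes on $[0,\infty)$ and satisfies $0\le\chi''\le2$. By the Daleckii--Krein formula \cite[Chapter V]{Bha}, the second derivative of $\Tr\chi$ at $\cM_t$ in a symmetric direction $G$ is
\[
\sum_{k,l}\frac{\chi'(\ell_k)-\chi'(\ell_l)}{\ell_k-\ell_l}\,G_{kl}^2 .
\]
Here $\ell_k$ are the eigenvalues of $\cM_t$, the matrix $G$ is written in an eigenbasis, and the quotient is $\chi''(\ell_k)$ when $\ell_k=\ell_l$. The quotients lie in $[0,2]$, and they vanish when both eigenvalues are nonnegative. So the sum is at most $4\|\Pi G\|_F^2$, where $\Pi$ projects onto the negative eigenspaces.

Apply It\^o's formula, use $\cM_0\succeq0$, and let $\chi(s)$ increase to $\min(s,0)^2$. For $\Psi(t)=\E\|\cM_t^-\|_F^2$ this gives $\Psi(t)\le2\int_0^t\sum_i\E\|\Pi G_i\|_F^2\,ds$. Since $\Pi\cM_t=-\cM_t^-$,
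\[
\sum_i\|\Pi\cM_tJ_i^\top\|_F^2=\Tr\Big(\cM_t^-\sum_iJ_i^\top J_i\,\cM_t^-\Big)\le\|\cM_t^-\|_F^2 .
\]
With \eqref{eq:err} we obtain $\Psi(t)\le\int_0^t(4\theta^{-2}\Psi(s)+4\mathcal E)\,ds$. By Gr\"onwall's inequality,
\[
\Psi(T)\le4T\mathcal Ee^{4T/\theta^2}=2C\theta^2r^2K^3(e^2/70)^K .
\]
This is at most $e^{-K}$ for large $K$, because $r^2\le e^{K/2}$ and $e^2/70<e^{-2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:orth}}
Put $z=W_T/\sqrt T$ and $\varepsilon=\|\cM_T^-\|_F+e^{-K}$, so that $\E\varepsilon^2\le1$. Define signed weights on $A$, depending on $z$, by
\[
\omega(x)=f_T(x)\lambda(x)+\varepsilon/M,\qquad p=\sum_x\omega(x).
\]
The degree-zero block of $\cM_T$ is $\E_\lambda[f_TP_x]$. Hence $\sum_x\omega(x)(Z_x\oplus1)\succeq e^{-K}\overline Z$. The last diagonal entry shows that $p>0$. The matrix $p^{-1}\sum_x\omega(x)Z_x$ is positive semidefinite and is an affine combination of points of $\mathcal L$. Therefore $p^{-1}\sum_x\omega(x)x\in Q$.

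Let $\alpha=\min_A\ip bx$ and $\Lambda(z)=h_Q(b+\sigma z)-\sigma\ip zm-\alpha$. Then
\[
p\Lambda\ge\sum_x\omega(x)\big(\ip bx-\alpha\big)+\sigma\sum_x\omega(x)\ip z{u_x}.
\]
The first sum has nonnegative expectation, since $\E\omega(x)\ge0$. For the second, $\E[f_T(x)\ip z{u_x}]=\sqrt T|u_x|^2$ and $|\E[\varepsilon\ip z{u_x}]|\le1$. Thus $\E[p\Lambda]\ge\sigma(\sqrt T\delta^2/4-1)$.

We have $1\le\E p\le2$. By \eqref{eq:hermite}, for large $K$,
\[
\E p^2\le2\big(e^{K/200}+2\theta^{-8K}e^{K/2}\big)+2\le e^K .
\]
The function $\Lambda$ is $3\sigma$-Lipschitz, as $|m|\le2$. Applying \ref{G1} to the density $p/\E p$ gives
\[
\E\Lambda\ge\sigma\big(\sqrt T\delta^2/8-1-3\sqrt{2K}\big)\ge\sigma\sqrt K\,(\theta\delta^2/12-6).
\]
Since $K\ge\log M/(20\log\theta)$, the right side is at least $L\sigma\sqrt{\log M}$. \qed

\section{Analysis of separated sets}\label{sec:sep}

The following theorem is the core of the paper. Its hypothesis on $b_0$ says that the noise raises the optimum by a constant fraction of the most it could.

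\begin{theorem}\label{thm:core}
For all $\delta,a\in(0,1]$ there is $c>0$ with the following property. Let $Y\subset\Ball$ be $\delta$-separated, let $\beta\ge\max(w(Y),1/c)$, and let $b_0\in\R^d$ satisfy $\E h_Y(b_0+z)\ge h_Y(b_0)+a\beta$. Then every relaxation $Q$ of $Y$ of size at most $e^{c\beta^2}$ satisfies
\[
\E h_Q(b_0+z)\ge\E h_Y(b_0+z)+c\beta .
\]
\end{theorem}

Corollary~\ref{cor:sep} is the case $b_0=0$, $a=1$, $\beta=w(X)$, combined with \ref{G3}.

\subsection{Setup and conventions}
Suppose that the theorem fails for some $\delta$ and $a$. Then there is a sequence of instances, indexed by $n$, with $\beta\to\infty$ and with relaxations $Q\subset\Ball$ of size $e^{o(\beta^2)}$ whose expected error is $o(\beta)$. We suppress $n$ and pass to subsequences freely.

Let $B$ be a Brownian motion in $\R^d$, and put
\begin{gather*}
f(v)=h_Y(b_0+v),\qquad F(v)=h_Q(b_0+v),\qquad\varphi(t)=\E f(B_t),\\
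D_t(x)=f(B_t)-\ip{b_0+B_t}x,\qquad\|v\|_Y=\max_{x\in Y}|\ip vx| .
\end{gather*}
We call $D_t(x)$ the \emph{depth} of $x$ at time $t$. Our assumption reads $\E F(B_1)=\varphi(1)+o(\beta)$. For bounded times, \ref{G1} gives
\begin{equation}\label{eq:conc}
f(B_t)=\varphi(t)+O_p(1),\qquad\|B_{t'}-B_t\|_Y\le\sqrt{|t'-t|}\,\beta+O_p(1).
\end{equation}
By Jensen's inequality and the bound $f(\sqrt{t'}z)-f(\sqrt tz)\le(\sqrt{t'}-\sqrt t)h_Y(z)$,
\begin{equation}\label{eq:phi}
0\le\varphi(t')-\varphi(t)\le(t'-t)\beta\qquad(1/2\le t\le t').
\end{equation}

We use a second parameter $\tau\in\{1/4,1/8,\dots\}$, which tends to zero \emph{after} $n\to\infty$. The symbol $o(\beta)$ refers to convergence in probability as $n\to\infty$ with $\tau$ fixed, and so does ``with high probability''. An event is \emph{typical} if $\lim_{\tau\to0}\liminf_n$ of its probability is $1$. A quantity is $\negl(\tau\beta)$ if, for every $\epsilon>0$, it is typically at most $\epsilon\tau\beta$ in absolute value. We define $\negl(\beta)$ in the same way.

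\subsection{Windows and late solutions}
Let $\Gamma=9C_0/\delta^2$.

\begin{lemma}\label{lem:count}
Fix $u\in(0,1]$ and $t\in[1/2,1]$. With high probability, at most $e^{\Gamma u\beta^2}$ points $x\in Y$ have $D_t(x)\le u\beta$.
\end{lemma}

\begin{proof}
Let $A$ be the set of these points. Then $\sqrt u\,w(A)\le\E_zf(B_t+\sqrt uz)-f(B_t)+u\beta$. By \ref{G1} and \eqref{eq:phi}, the right side is at most $2u\beta+O_p(1)$. So $w(A)\le3\sqrt u\beta$ with high probability, and \ref{G3} applies.
\end{proof}

\begin{definition}
A \emph{late solution} is a random element $y$ of $Y\cup\{\bot\}$, one for each $n$, with two properties. First, for some deterministic times $t_*\le1$ tending to $1$, it is a function of $(B_s)_{s\ge t_*}$ and of auxiliary randomness independent of $B$. Second, $D_1(y)=o(\beta)$.
\end{definition}

The symbol $\bot$ records a failed construction. Every statement about $y$ is understood on the event $y\ne\bot$.

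\begin{lemma}\label{lem:late}
If $y$ is a late solution and $t=1-\tau$, then
\begin{equation}\label{eq:bridge}
\ip{B_1-B_t}y=\tau\ip{B_1}y+o(\beta),
\end{equation}
and $D_t(y)\le2\tau\beta$ with high probability.
\end{lemma}

\begin{proof}
For large $n$ we have $t<t_*$. The Gaussian vector $B_t-(t/t_*)B_{t_*}$ is independent of $y$, so its inner product with $y$ is $O_p(1)$. Also $\|B_1-B_{t_*}\|_Y=o(\beta)$ by \eqref{eq:conc}. This proves \eqref{eq:bridge}. Next,
\[
D_t(y)=f(B_t)-f(B_1)+D_1(y)+\ip{B_1-B_t}y,
\]
which is at most $\tau\beta+o(\beta)$ by \eqref{eq:conc}, \eqref{eq:phi} and \eqref{eq:bridge}.
\end{proof}

\subsection{Conditioning acts as a constant drift}

\begin{lemma}\label{lem:drift}
Let $U$ be a tuple of $j\ge0$ late solutions. Along a subsequence, there is a random vector $S$ with $\E|S|^2=O(\beta^2)$, not depending on $\tau$, for which the following holds. For each $\tau$, with $t=1-\tau$, there are deterministic numbers $\sigma\to\sqrt\tau$, a vector $b$ determined by $(B_t,U)$, and a standard Gaussian vector $z$ determined by $(B,U)$ and independent of $(B_t,U)$, such that
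\begin{enumerate}[label=(\alph*)]
\item\label{da} $|b-B_t-\tau S|=\negl(\tau\beta)$;
\item\label{db} $\|B_1-b-\sigma z\|_Y=\negl(\tau\beta)$;
\item\label{dc} $\E_zF(b+\sigma z)\le\varphi(1)+\negl(\tau\beta)$, where $\E_z$ averages over $z$ only.
\end{enumerate}
We call $S$ a \emph{drift} of $U$. For the empty tuple we may take $S=0$.
\end{lemma}

\begin{proof}
Choose $t_*\to1$ that works for all entries of $U$, and let $(S_s)$ and $\widetilde B$ be as in Lemma~\ref{lem:follmer}.

We first bound the drift. By Lemmas~\ref{lem:count} and~\ref{lem:late}, with high probability every entry of $U$ lies in a set that is determined by $B_t$ and has at most $1+e^{2\Gamma\tau\beta^2}$ elements. By \ref{G3}, $U$ takes only $e^{O(\beta^2)}$ values in total. Therefore $H(U\mid B_t)\le(2j\Gamma\tau+o(1))\beta^2$. Since $\E|S_s|^2$ is nondecreasing in $s$, Lemma~\ref{lem:follmer} on $[1-\tau,1-\tau/2]$ gives
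\[
\E|S_{1-\tau}|^2\le(8j\Gamma+o(1))\beta^2 .
\]
Pass to a subsequence along which $\beta^{-2}\E|S_{1-\tau}|^2$ converges to a limit $V(\tau)$ for every $\tau$. As $\tau\downarrow0$, these limits increase to some $V(0)\le8j\Gamma$.

Now choose times $T\to1$ so slowly that $T<t_*$ and $\beta^{-2}\E|S_T|^2\to V(0)$, and put $S=S_T$. Martingale increments are orthogonal, so
\begin{equation}\label{eq:plateau}
\beta^{-2}\E|S-S_t|^2\to V(0)-V(\tau),
\end{equation}
and the right side tends to zero with $\tau$. Define
\[
\sigma^2=T-t,\qquad b=B_t+\sigma^2S_t,\qquad z=(\widetilde B_T-\widetilde B_t)/\sigma .
\]
Then \ref{da} follows from \eqref{eq:plateau}. Moreover,
\[
\xi:=B_T-b-\sigma z=\int_t^T(S_s-S_t)\,ds
\]
satisfies $\E|\xi|^2\le\tau^2\E|S-S_t|^2$, so $|\xi|=\negl(\tau\beta)$. As $\|B_1-B_T\|_Y=o(\beta)$, this proves \ref{db}. Finally, by \ref{G1} and Jensen's inequality,
\[
\E_zF(b+\sigma z)=F(b+\sigma z)+O_p(1)\le F(B_T)+|\xi|+O_p(1)\le\E F(B_1)+|\xi|+O_p(1),
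\]
which proves \ref{dc}.
\end{proof}

\subsection{Shrinking the radius}
Fix the constant $\eta$ given by Proposition~\ref{prop:orth} for $\delta$ and $L=40$. The point of the argument is that this one value of $\eta$ works at every stage.

\begin{lemma}\label{lem:step}
For every $j\ge0$ the following holds along a subsequence. There are a tuple $U$ of $j$ late solutions, a drift $S$ of $U$, a vector $m$ determined by $U$, a late solution $y$, and a constant $\kappa>0$ such that the event
\begin{equation}\label{eq:inv}
y\ne\bot,\qquad|y-m|^2\le1-j\eta^2,\qquad\ip{B_1-S}y\ge\kappa\beta
\end{equation}
has probability bounded away from zero.
\end{lemma}

The last condition says that $y$ has macroscopic energy which the drift does not explain. For $j>\eta^{-2}$ the event \eqref{eq:inv} is empty. So the lemma gives a contradiction, and proves Theorem~\ref{thm:core}.

\begin{proof}
For $j=0$, take $S=m=0$ and let $y$ maximize $\ip{b_0+B_1}\cdot$ over $Y$. Then $\ip{B_1}y\ge f(B_1)-f(0)\ge a\beta-O_p(1)$.

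Suppose that the statement holds for $j$. The variable $\ip{B_1-S}y/\beta$ is tight. After changing $\kappa$ and passing to a subsequence, there is therefore an event $E$, of probability at least a constant $p>0$, on which \eqref{eq:inv} holds and
\[
2\kappa\beta\le\ip{B_1-S}y\le4\kappa\beta .
\]
Let $U^+=(U,y)$, and let $S^+$ be a drift of $U^+$. For a small $\tau$, let $t=1-\tau$. Let $b,\sigma,z$ and $b^+,\sigma^+,z^+$ be given by Lemma~\ref{lem:drift} for $U$ and $U^+$ respectively. Set
\[
s=\frac{\kappa^2\tau\beta^2}{32},\qquad\zeta=\frac{\kappa^2}{64\Gamma},\qquad\gamma=\frac\zeta4 .
\]

\paragraph{Step 1: the candidates.}
Let $\iota(x)=\varphi(1)-\ip{b_0+b}x$, which measures depth for the tilted objective $b_0+b$. Let $A$ be the set of $x\in Y$ with
\[
\kappa\tau\beta\le\iota(x)\le5\kappa\tau\beta,\qquad D_t(x)\le2\tau\beta,\qquad|\ip{B_t}x|\le2\beta,\qquad|x-m|^2\le1-j\eta^2 .
\]
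This set is determined by $(B_t,U)$. Since $y$ is late, $\varphi(1)=\ip{b_0+B_1}y+o(\beta)$. Together with \eqref{eq:bridge} and Lemma~\ref{lem:drift}\ref{da}, this gives
\begin{equation}\label{eq:iota}
\iota(y)=\ip{B_1-b}y+o(\beta)=\tau\ip{B_1-S}y+\negl(\tau\beta).
\end{equation}
By \eqref{eq:iota}, \eqref{eq:conc} and Lemma~\ref{lem:late}, it is typical that $E$ implies $y\in A$.

\paragraph{Step 2: $y$ has many correlated neighbors.}
Join two distinct points $x,x'\in A$ by an edge if
\begin{equation}\label{eq:edge}
|\ip{x-m}{x'-m}|>\eta,\qquad|D_t(x)-D_t(x')|\le\gamma\tau\beta,\qquad|\ip{B_t}{x-x'}|\le\gamma\beta .
\end{equation}
We can partition $A$ into $O(1+\gamma^{-2})$ classes inside each of which the last two conditions always hold.

Suppose that one class contains an independent set of more than $e^s+1$ points. At most one of them is at distance less than $\delta/2$ from $m$, and we discard it. As $Q$ has size $e^{o(\beta^2)}$, Proposition~\ref{prop:orth} applies to the remaining points for large $n$. It gives
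\[
\E_zF(b+\sigma z)\ge\varphi(1)-5\kappa\tau\beta+40\sigma\sqrt s\ge\varphi(1)+2\kappa\tau\beta .
\]
By Lemma~\ref{lem:drift}\ref{dc}, this typically does not happen. So, typically, the graph has independence number $O((1+\gamma^{-2})e^s)$.

Let $A'$ be the set of vertices of degree less than $e^s$. It contains an independent set of size at least $|A'|/(e^s+1)$, so typically $|A'|\le e^{3s}$. The set $A'$ is independent of $z$. By \ref{G1} and \ref{G2}, typically
\[
\max_{x\in A'}\sigma\ip zx\le\sigma\sqrt{6s}+O_p(1)<\kappa\tau\beta/2 .
\]
On the other hand, \eqref{eq:iota} and Lemma~\ref{lem:drift}\ref{db} show that on $E$ we have $\sigma\ip zy\ge2\kappa\tau\beta-\negl(\tau\beta)$. Hence $\Pr(y\in A\setminus A')\ge p/2$ for all small $\tau$ and large $n$.

\paragraph{Step 3: the next solution.}
There is a deterministic sign $\varsigma$, depending on $n$ and $\tau$, such that with probability at least $p/4$ the point $y$ lies in $A$ and has at least $e^s/2$ neighbors $x$ with $\varsigma\ip{y-m}{x-m}>\eta$. On this event, let $y'$ be a uniformly random such neighbor, chosen with fresh auxiliary randomness. Otherwise let $y'=\bot$.

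The new center $m'=m+\varsigma\eta(y-m)$ is determined by $U^+$; we set $m'=0$ if $y=\bot$. It satisfies
\begin{equation}\label{eq:radius}
|y'-m'|^2\le|y'-m|^2-2\eta^2+\eta^2|y-m|^2\le1-(j+1)\eta^2 .
\end{equation}

\paragraph{Step 4: the new drift does not explain $y'$.}
We work on the event $y'\ne\bot$. Given $B$ and $U^+$, the point $y'$ is uniform on at least $e^s/2$ points. By Lemma~\ref{lem:count}, with high probability at most $e^{\Gamma\zeta\tau\beta^2}=e^{s/2}$ points have $D_1\le\zeta\tau\beta$. So $D_1(y')>\zeta\tau\beta$ with high probability, whereas $D_1(y)=o(\beta)$. By \eqref{eq:edge},
\begin{equation}\label{eq:split}
\ip{B_1-B_t}{y-y'}=\big(D_1(y')-D_1(y)\big)-\big(D_t(y')-D_t(y)\big)\ge(\zeta-\gamma)\tau\beta-o(\beta).
\end{equation}
Both $y$ and $y'$ are functions of $(B_t,U^+)$ and the fresh randomness, so they are independent of $z^+$. Parts \ref{da} and \ref{db} of Lemma~\ref{lem:drift} for $U^+$ therefore give
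\[
\ip{B_1-B_t}x=\tau\ip{S^+}x+\negl(\tau\beta)\qquad\text{for }x\in\{y,y'\}.
\]
Comparing this with \eqref{eq:split} and with \eqref{eq:bridge}, we obtain
\[
\ip{S^+}{y-y'}\ge(\zeta-\gamma)\beta-\negl(\beta),\qquad\ip{B_1-S^+}y=\negl(\beta).
\]
Also $\ip{B_1}{y'-y}\ge-\gamma\beta-\negl(\beta)$, by \eqref{eq:edge} and \eqref{eq:conc}. Adding the three relations,
\begin{equation}\label{eq:innov}
\ip{B_1-S^+}{y'}\ge(\zeta-2\gamma)\beta-\negl(\beta)=\zeta\beta/2-\negl(\beta).
\end{equation}

\paragraph{Step 5: letting $\tau\to0$.}
For each small $\tau$ and all large $n$, with probability at least $p/8$ we have $y'\ne\bot$, the bound \eqref{eq:radius}, and $\ip{B_1-S^+}{y'}\ge\zeta\beta/3$. Choose $\tau=\tau(n)\to0$ so slowly that this remains true and that $U^+$ depends on $B$ only after time $1-\tau(n)$.

Then $y'$ also depends on $B$ only after that time. Moreover,
\[
D_1(y')\le D_t(y')+2\|B_1-B_t\|_Y=o(\beta).
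\]
So $y'$ is a late solution, and $(U^+,S^+,m',y')$ satisfies the statement for $j+1$ with the constant $\zeta/3$.
\end{proof}

\section{From overlap gaps to separated sets}\label{sec:ogp}

In this section we write $h=h_X$ and $e_b(s)=\E h(b+sz)-h(b)$.

\subsection{Localizing to a window}

\begin{proposition}\label{prop:local}
For all $\delta,a\in(0,1]$ there is $c>0$ with the following property. Let $X\subset\Ball$ be finite, let $b\in\R^d$, and let $\Delta,\sigma>0$ satisfy
\[
\Delta/\sigma\ge1/c,\qquad e_b(\sigma)\ge2a\Delta,\qquad e_b(2\sigma)\le\Delta .
\]
Suppose that $\cW=X_\Delta(b)$ has a $(\nu,\delta)$-gap and that $\nu^2\log|\cW|\le c\Delta^2/\sigma^2$. Then $\cW$ has $\exp(\Theta_{\delta,a}(\Delta^2/\sigma^2))$ clusters, and every relaxation $Q$ of $X$ of size at most $\exp(c\Delta^2/\sigma^2)$ satisfies
\[
\E h_Q(b+\sigma z)\ge\E h(b+\sigma z)+c\Delta .
\]
\end{proposition}

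\begin{proof}
Put $\beta=\Delta/\sigma$. Since $2\sigma w(\cW)\le e_b(2\sigma)+\Delta$, we have $w(\cW)\le\beta$.

Points outside the window matter little. Indeed, for $x\in X\setminus\cW$,
\[
\ip{b+\sigma z}x=\tfrac12\ip bx+\tfrac12\ip{b+2\sigma z}x\le h(b)+\tfrac12\big(h(b+2\sigma z)-\E h(b+2\sigma z)\big).
\]
If $x_*$ is optimal for $b$, then $h_\cW(b+\sigma z)\ge h(b)+\sigma\ip z{x_*}$. By \ref{G1}, it follows that
\[
\E h(b+\sigma z)\le\E h_\cW(b+\sigma z)+2\sigma .
\]

Let $Y$ contain one maximizer of $\ip b\cdot$ from each cluster. Then $Y$ is $\delta$-separated, $w(Y)\le\beta$ and $h_Y(b)=h(b)$. Every point of $\cW$ is within distance $\nu$ of a point of $Y$ that is at least as good for $b$. So \ref{G2} gives
\begin{equation}\label{eq:loss}
\E h(b+\sigma z)-\E h_Y(b+\sigma z)\le2\sigma+\sigma\nu\sqrt{2\log|\cW|}\le(2c+\sqrt{2c})\Delta .
\end{equation}
For small $c$ we deduce that $\E h_Y(b+\sigma z)\ge h_Y(b)+a\Delta$. In particular $a\beta\le w(Y)\le\beta$, and the number of clusters follows from \ref{G2} and \ref{G3}.

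Theorem~\ref{thm:core} now applies with $b_0=b/\sigma$. If $c_1$ is its constant and $c\le c_1$, we get $\E h_Q(b+\sigma z)\ge\E h_Y(b+\sigma z)+c_1\Delta$. By \eqref{eq:loss}, it suffices to choose $c$ with $3c+\sqrt{2c}\le c_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
For $0<s\le1$, the vector $g'=(g+sz)/\sqrt{1+s^2}$ is standard Gaussian, and
\[
h(g+sz)-h(g)=(\sqrt{1+s^2}-1)\,h(g')+\big(h(g')-h(g)\big).
\]
By \ref{G1} and \ref{G4}, this has standard deviation at most $2s$, and hence so does its conditional expectation $e_g(s)$. Its mean lies between $0.4s^2\beta$ and $0.5s^2\beta$. By Chebyshev's inequality,
\begin{equation}\label{eq:es}
s^2\beta/4\le e_g(s)\le s^2\beta\qquad\text{with probability }1-O(s^{-2}\beta^{-2}).
\end{equation}

Take $\Delta=\mu\beta$ and $\sigma=\sqrt\mu/2$, so that $\Delta^2/\sigma^2=4N$. With probability $1-O(1/N)$, we have $e_g(\sigma)\ge\Delta/16$ and $e_g(2\sigma)\le\Delta$. On this event, whenever the window has the gap and satisfies \eqref{eq:narrow}, Proposition~\ref{prop:local} applies with $b=g$ and $a=1/32$. Let $c_2$ be its constant. It gives the stated number of clusters.

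For small $c$, the proposition applies with probability at least $1/3$. Since $h_Q\ge h$ everywhere,
\[
\E h_Q(g+\sigma z)\ge\E h(g+\sigma z)+c_2\mu\beta/3 .
\]
Finally, $g+\sigma z$ has the law of $\sqrt{1+\sigma^2}\,g$, and both support functions are homogeneous. Dividing by $\sqrt{1+\sigma^2}\le2$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:det}}
Let $\sigma=\Delta/\sqrt{8\log|X|}$ and $\epsilon_0=1/(2\sqrt{8C_0})$. By \ref{G2}, $e_b(2\sigma)\le2\sigma w(X)\le\Delta$. The set $X_{\epsilon\Delta}(b)$ contains at least $|X|^\kappa$ points that are $\delta$-separated, so \ref{G3} gives
\[
e_b(\sigma)\ge\sigma\delta\sqrt{\kappa\log|X|/C_0}-\epsilon\Delta=\epsilon\Delta .
\]
As $\Delta^2/\sigma^2=8\log|X|$, Proposition~\ref{prop:local} applies with $a=\min(1,\epsilon/2)$ once $c$ is small enough. Every relaxation of size at most $|X|^c$ therefore has a positive error, and cannot equal $\conv X$. \qed

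\begin{remark}[Wide clusters]
Condition \eqref{eq:narrow} can be dropped when the clusters are already nearly orthogonal. Fix $\kappa>0$. Suppose that, with probability at least $1/2$, the window $X_{\mu\beta}(g)$ contains $e^{\kappa N}$ unit vectors whose pairwise inner products are at most $\eta(\kappa)$ in absolute value. Apply Proposition~\ref{prop:orth} with $m=0$, $\sigma=\sqrt\mu$ and $L=3/\sqrt\kappa$. It gives $\E_zh_Q(g+\sigma z)\ge h(g)+2\mu\beta$, while \eqref{eq:es} gives $\E_zh(g+\sigma z)\le h(g)+\mu\beta$. So the integrality gap of Theorem~\ref{thm:main} holds with a constant $c=c(\kappa)$.
\end{remark}

\section{Conclusions}\label{sec:conc}
The shortest path example shows that an overlap gap can be removed by changing the formulation. Our results limit how far this can go within convex programming. When the clusters are narrow, a linear or semidefinite lift must pay a fixed power of their number.

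Several questions remain. We do not treat clusters that are both wide and far from orthogonal, and the box example shows that some further hypothesis is needed there. The constant $c(\delta)$ comes from a compactness argument and is not explicit; products of simplices show that it is $O(\delta^2)$ in Corollary~\ref{cor:sep}. The theorems bound the value of a relaxation, and do not rule out that an inaccurate relaxation can be rounded well. Finally, the question in \cite{KS} also concerns Markov chains, and it would be interesting to find a class of nonconvex lifts for which free energy barriers persist in the same way.

\end{document}
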